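# Vacua and the Dolbeault Geometric Langlands Equivalence for Reduced Spectral Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Dolbeault geometric Langlands conjecture of Pădurariu and Toda for $\mathrm{GL}_r$ over the whole locus of reduced spectral curves, in every rank and with no restriction on the singularities. We present both sides as global complete intersections and, in the language of Elliott and Yoo, view nilpotent singular support as the restriction to a single vacuum. The local operators then act through the Hitchin base, so one equivalence between smooth stacks gives the correspondence for all vacuum conditions at once. We prove that equivalence by splitting Arinkin's Poincaré sheaf according to its charges under the unbroken gauge group. The argument applies to every family of connected reduced locally planar curves, and it also gives the duality of quasi-BPS categories. Non-reduced spectral curves are not treated.

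## 1 Introduction

### 1.1 Goals

The classical limit of the geometric Langlands correspondence should be a Fourier transform along the fibers of the Hitchin system. Over integral spectral curves this is a theorem of Arinkin. Once a spectral curve becomes reducible, the stack of Higgs bundles is neither smooth nor quasi-compact, and it's no longer obvious which categories to compare. Pădurariu and Toda [PT1] proposed an answer. Our goal is to prove their conjecture over all reduced spectral curves.

We'll handle the two difficulties separately. For the singularities we use base change from a versal family, and we describe singular support in the language of Elliott and Yoo [EY], in which a singular support condition is a support condition for an algebra of local operators. For the failure of quasi-compactness we use a new estimate on the Poincaré sheaf at the points where the gauge symmetry is enhanced.

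We work over $\mathbb C$. Categories are dg categories, and functors are derived unless we say otherwise.

### 1.2 Duality for Hitchin Systems

Fix a smooth projective curve $X$ of genus $g\ge2$ and a rank $r$. Write $\mathrm{Higgs}(d)$ for the derived stack of Higgs bundles of rank $r$ and degree $d$. Donagi and Pantev [DP] formulated a duality for sheaves on these stacks and proved it over a dense open subset of the Hitchin base. Arinkin [Ar] extended the kernel to a Cohen–Macaulay sheaf over integral spectral curves, and showed that it still defines an equivalence. Melo, Rapagnetta and Viviani [MRV] did the same for fine compactified Jacobians of reduced curves. Those are defined by generic stability conditions, so they contain no strictly semistable sheaves.

In the formulation of [PT1] the two sides are treated differently. One side is restricted to the semistable locus. The other side uses the entire stack, but bounds the weights with which automorphisms act on fibers. The result is called the *limit category*, written $\mathrm{IndL}$; we recall it in Section 2.3.

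**Conjecture** (Pădurariu–Toda). *For all integers $d,e$ there is an equivalence, linear over the Hitchin base,*
$$\mathrm{IndCoh}_{\mathcal N}(\mathrm{Higgs}(e)^{\rm ss})_{-d}\simeq \mathrm{IndL}_{\mathcal N}(\mathrm{Higgs}(d))_e .$$

Here $\mathcal N$ is the nilpotent singular support condition of Arinkin and Gaitsgory [AG]. The outer subscripts give the weight of the scalar automorphisms.

The closest earlier results are due to Toda. He proved the conjecture for $\mathrm{GL}_2$ over the locus of reduced spectral curves [To1], and for groups of type A over an open set strictly larger than the locus of integral curves [To2]. He has also proposed a version for curves on other surfaces [To3]. To our knowledge the case of general reduced spectral curves was open for every $r\ge3$.

### 1.3 Singular Support and Vacua

Suppose a derived stack is cut out of a smooth stack by a map to a vector space $V$. Then $\mathrm{Sym}(V[-2])$ acts on its ind-coherent sheaves, and supports for this action are singular support conditions [AG]. Elliott and Yoo applied the equivariant form of this construction to flat connections. They interpreted the operators as local observables and their spectrum as the space of vacua. Nilpotent singular support then means support at the vacuum $0$.

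Over reduced spectral curves we can choose such a presentation with the equations pulled back from the base. To do so, we let the spectral curve deform abstractly, outside of $T^*X$. The stack of sheaves on the resulting versal family is smooth, and the Higgs stack is recovered by base change. The same local operators therefore act on both sides of the conjecture, and they commute with any Fourier transform relative to the base. So we'll first prove an equivalence with no singular support condition, and only afterwards choose a vacuum.

### 1.4 Constructions and Results

Write $\mathcal H(d)\subset\mathrm{Higgs}(d)$ for the open substack where the spectral curve is reduced.

**Theorem** (Theorem 4.1). *For all $r,d,e$, the Poincaré sheaf defines an equivalence, linear over the Hitchin base,*
$$\Phi\colon\mathrm{IndCoh}(\mathcal H(e)^{\rm ss})_{-d}\xrightarrow{\ \sim\ }\mathrm{IndL}(\mathcal H(d))_e .$$
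*It restricts to an equivalence between the subcategories with nilpotent singular support.*

This is a special case of Theorem 3.6, which holds for any family of connected reduced locally planar curves and any polarization.

Let's outline the proof. At a decomposable sheaf $F$, the torus $\mathrm{Aut}(F)$ splits the restriction $P_F$ of the Poincaré sheaf into summands of definite weight. Each summand is Cohen–Macaulay, so its weight can be read off at a line bundle. This shows that $\Phi$ lands in the limit category.

The key step applies the same observation to the dual of $P$, with the two factors exchanged. It gives a sharp bound on the summand of lowest weight (Proposition 3.3), without any local description of $P$ at the singularities of the curve. The bound lets us compute morphisms on the full stack by restricting to fine compactified Jacobians. There, a dimension count reduces us to Arinkin's theorem.

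**Remark 1.1.** Several ingredients are borrowed.

- The kernel, and the support argument in Proposition 3.4, are Arinkin's. They were adapted to reducible curves in [MRV].
- The estimate in Lemma 2.10 goes back to Teleman [Te] and Halpern-Leistner [HL].
- Symmetric weight conditions come from [ŠV, HLS].
- Extending objects across unstable strata using half-open weight intervals is part of the theory of limit categories [PT1].

### 1.5 Summary of the Paper

Section 2 sets up the stacks and categories, and proves two general facts about limit categories. In Section 3 we analyze the Poincaré sheaf and prove the equivalence, first for versal families and then in general. Section 4 contains the applications to Higgs bundles and quasi-BPS categories. In Appendix A we recall Arinkin's construction and check that it applies in the generality we need.

## 2 Limit Categories and Vacua

### 2.1 Families of Curves

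From now on a *curve* is a connected reduced projective curve with locally planar singularities, of a fixed arithmetic genus $p$. Curves form a smooth algebraic stack $\mathfrak B$. A *family* is a map $S\to\mathfrak B$ from a separated quasi-smooth derived scheme of finite type. It is *versal* if this map is smooth.

We write $\mathcal J_S\to S$, or just $\mathcal J$, for the pullback of the stack of torsion-free sheaves having rank one on every component. The substack $\mathcal J^d$ is where $\deg F=\chi(F)-\chi(\mathcal O_C)$ equals $d$.

**Proposition 2.1.** *Let $B$ be a versal family.*

1. *The stack $\mathcal J$ is smooth, and is flat over $B$. Its fibers are reduced local complete intersections of pure dimension $p-1$, in which the line bundles are dense.*
2. *The locus of curves with $\delta(C)=k$ has codimension at least $k$. Here $\delta(C)=\dim\mathcal O_{\widetilde C}/\mathcal O_C$, where $\widetilde C$ is the normalization.*

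The first part follows from standard facts about Hilbert schemes, as we recall in Appendix A. The second is the usual bound on equigeneric strata [DH]. In particular, the sheaves that are not line bundles have codimension at least two in $\mathcal J$.

The algebra $\mathrm{End}(F)\subset H^0(\mathcal O_{\widetilde C})$ is a product of copies of $\mathbb C$, one for each indecomposable summand. We call $F$ *simple* if there is only one. A cocharacter $\lambda$ of $\mathrm{Aut}(F)$ assigns an integer $\lambda_D$ to each irreducible component $D$. For any such assignment put
$$\eta_\lambda=\sum_{\{D,D'\}}|\lambda_D-\lambda_{D'}|\,D\cdot D',$$
where the sum is over unordered pairs of distinct components. Since $C$ is connected, $\eta_\lambda\ge\max\lambda-\min\lambda$.

**Lemma 2.2.** *In a versal family, the positive $\lambda$-weights of $T_F\mathcal J$ sum to $\eta_\lambda$, and the negative ones sum to $-\eta_\lambda$.*

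*Proof.* Decompose $F=\bigoplus F_a$ by weights, with $F_a$ supported on the subcurve $C_a$. The tangent space to $B$ has weight zero. So the rest of $T_F\mathcal J$ is the sum over $a\ne c$ of the spaces $\mathrm{Ext}^1_C(F_a,F_c)$, in weight $c-a$. Each is the space of sections of the corresponding $\mathcal Ext^1$ sheaf, because $\mathcal Hom(F_a,F_c)=0$.

Locally embed $C$ in a smooth surface. Any extension of $F_a$ by $F_c$ on the surface is killed by the equation of $C$, so we may compute there. On the surface only $\mathcal Ext^1$ is nonzero, so its length is the intersection number $C_a\cdot C_c$. ∎

### 2.2 Stability

For a subcurve $D\subset C$, let $F_D$ be the restriction of $F$ to $D$ modulo torsion, and set
$$f_F(D)=\chi(F_D)+\tfrac12\deg(\omega_C|_D).$$
We have $f_F(C)=\deg F$. For a line bundle $G$, adjunction gives $f_G(D)=\deg(G|_D)+\frac12D\cdot D^c$, where $D^c$ is the complementary subcurve.

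**Definition 2.3.** A *polarization* $q$ is a real linear combination of line bundles on the total space of the family of curves. Write $q_D$ for its degree on a subcurve $D$ of a fiber. A sheaf $F$ is *$q$-semistable* if $q_D\le f_F(D)$ for all $D$, with equality for $D=C$. These sheaves form an open substack $\mathcal J_q\subset\mathcal J$.

We write $\langle\lambda,q\rangle=\sum_D\lambda_Dq_D$, summing over components. We use the same notation with a line bundle in place of $q$.

**Definition 2.4.** A *marked family* is a versal family with connected affine base $B$, together with sections $x_1,\dots,x_n$ through the smooth locus that meet every component of every fiber.

In a marked family we identify $q\in\mathbb R^n$ with the polarization $\sum q_ix_i$. Simpson's construction [Si, Al] shows that $\mathcal J_q$ is of finite type and has a good moduli space $M_q$ that is projective over $B$. To apply it, replace $q$ by a rational vector with the same semistable sheaves, and twist by a sufficiently positive line bundle.

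The lines $F_{x_i}$ define a torsor $Y_q\to\mathcal J_q$ for $T=\mathbb G_m^n$. Each group $\mathrm{Aut}(F)$ embeds in $T$, so $Y_q\to M_q$ is representable and cohomologically affine, hence affine. Thus $\mathcal J_q=[Y_q/T]$ with $Y_q$ a smooth scheme. We regard cocharacters of $\mathrm{Aut}(F)$ as elements of $\mathbb Z^n$, and normalize weights so that $F_{x_i}$ has weight $\lambda_i$.

Let $\mathfrak a_d=\{q\in\mathbb R^n:\sum q_i=d\}$. To $F\in\mathcal J^d$ we attach the convex polyhedron
$$\Pi(F)=\{q\in\mathfrak a_d: F\text{ is $q$-semistable}\}.$$
Say that $\lambda\in\mathbb R^n$ is *adapted* to $C$ if $\lambda_i$ depends only on the component containing $x_i$. In that case we filter $F$ by the maximal subsheaves supported on the subcurves $\{\lambda\ge c\}$, and write $\mathrm{gr}_\lambda F$ for the associated graded sheaf.

**Lemma 2.5.**

1. *The polyhedron $\Pi(F)$ is nonempty. It has nonempty interior in $\mathfrak a_d$ if and only if $F$ is simple.*
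2. *A point $z\in\Pi(F)$ minimizes $\langle\lambda,-\rangle$ if and only if $\lambda$ is adapted to $C$ and $\mathrm{gr}_\lambda F$ is $z$-semistable. In particular, a cocharacter of $\mathrm{Aut}(F)$ is constant on $\Pi(F)$.*
3. *If $G$ is a line bundle and $\lambda$ is adapted, then $\langle\lambda,\Pi(G)\rangle=\langle\lambda,G\rangle+[-\eta_\lambda/2,\eta_\lambda/2]$.*

*Proof.* Consider the complex $F_{D\cup D'}\to F_D\oplus F_{D'}\to F_{D\cap D'}$, where $D\cap D'$ means the union of the common components. The first map is injective, the second is surjective, and the middle cohomology has finite length. So $f_F$ is submodular, and $\Pi(F)$ is the preimage of its base polytope under $q\mapsto(q_D)$.

We now use the basic theory of these polytopes [Ed]. A base polytope is nonempty. It has full dimension unless $f_F(D)+f_F(D^c)=f_F(C)$ for some proper nonempty $D$, and this equation says that $F=F_D\oplus F_{D^c}$. This gives (1).

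A vector $\lambda$ that isn't adapted is unbounded below on $\Pi(F)$. If $\lambda$ is adapted, the greedy algorithm says that $z$ is a minimum exactly when $z_D=f_F(D)$ for all the subcurves $D=\{\lambda\le c\}$. These equalities say that the steps of the filtration have the same slope as $F$, or equivalently that $\mathrm{gr}_\lambda F$ is semistable. This gives (2). Substituting the formula for $f_G$ in these equalities, for both $\lambda$ and $-\lambda$, gives (3). ∎

For $\Omega\subset\mathfrak a_d$ put $\mathcal J_\Omega=\bigcup_{q\in\Omega}\mathcal J_q$. Every $\Pi(F)$ is cut out by inequalities $\sum_{i\in I}q_i\le c$ with $c\in\frac12\mathbb Z$. So a bounded set $\Omega$ has only finitely many distinct intersections with these polyhedra, and $\mathcal J_\Omega$ is then quasi-compact. As $\Omega$ ranges over open balls, these substacks exhaust $\mathcal J^d$. If $\Omega$ is a small enough ball around $q$, then $\mathcal J_\Omega=\mathcal J_q$.

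We call $q$ *generic* if $\langle\lambda,q\rangle\notin\frac12\mathbb Z$ for every non-constant $\lambda\in\mathbb Z^n$. Generic points are dense in $\mathfrak a_d$. For generic $q$ every semistable sheaf is stable, and the line $F_{x_1}$ identifies $\mathcal J_q$ with $M_q\times B\mathbb G_m$.

**Example 2.6.** Let $C$ be two lines meeting at a point, with one marking on each, so that $\mathfrak a_d\cong\mathbb R$. The polyhedra of line bundles are the intervals $[a-\frac12,a+\frac12]$ with $a\in\mathbb Z$. Those of decomposable sheaves are the endpoints. The fiber of $\mathcal J^d$ is an infinite chain, and $\mathcal J_\Omega$ keeps finitely many links.

### 2.3 Limit Categories

**Definition 2.7.** Let $\theta$ be a polarization on a family $S$, and let $U\subset\mathcal J_S$ be open. The category $\mathrm L_\theta(U)\subset\mathrm{Coh}(U)$ consists of the bounded coherent complexes $A$ with the following property. For every $\mathbb C$-point $F$ of $U$ and every cocharacter $\lambda$ of $\mathrm{Aut}(F)$, the weights of the derived fiber $A|_F$ lie in
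$$\langle\lambda,\theta\rangle+[-\eta_\lambda/2,\ \eta_\lambda/2].$$
The *limit category* is $\mathrm{IndL}_\theta(\mathcal J^d_S)=\lim_U\mathrm{Ind}(\mathrm L_\theta(U))$, where $U$ runs over the quasi-compact open substacks of $\mathcal J^d_S$.

For quasi-compact $U$ we have $\mathrm{IndCoh}(U)=\mathrm{Ind}(\mathrm{Coh}(U))$ by [DG, Theorem 3.3.5]. So the limit category is a full subcategory of $\mathrm{IndCoh}(\mathcal J^d_S)$. Taking $\lambda$ constant shows that its objects have central weight $\theta_C$.

**Lemma 2.8.** *Let $S\to B$ be a closed embedding of families with $B$ versal, and let $i\colon\mathcal J_S\to\mathcal J_B$ be the induced map. For coherent $A$, the fibers $A|_F$ and $(i_*A)|_F$ have the same set of weights.*

*Proof.* The fiber $(i_*A)|_F$ is a bounded module over the connective local dg algebra $\Lambda=\mathcal O_S\otimes_{\mathcal O_B}\mathbb C$, which has weight zero. We have $A|_F=(i_*A)|_F\otimes_\Lambda\mathbb C$. Now apply Nakayama's lemma to each weight space. ∎

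**Remark 2.9.** The general definition in [PT1] bounds weights after a local pushforward to a smooth ambient stack, and involves the weights of the obstruction bundle. In our presentation that bundle has weight zero. By Lemmas 2.2 and 2.8, their definition therefore reduces to the one above.

### 2.4 Wall-Crossing

In this subsection we fix a marked family and any vector $\theta\in\mathbb R^n$. All the stacks are smooth, so coherent complexes are perfect.

We need a standard estimate. Let $Y=\mathrm{Spec}\,R$ be of finite type, with a grading defined by a cocharacter $\lambda$. Write $Y^\lambda$ for the fixed scheme, and put $Y_+=V(R_{>0})$ and $Y_-=V(R_{<0})$. If $Y$ is smooth, then $Y_\pm\to Y^\lambda$ are bundles of affine spaces over a smooth base.

**Lemma 2.10.** *Let $A$ be an equivariant perfect complex on $Y$ whose fibers along $Y^\lambda$ have weights in $[a,b]$.*

1. *If $N$ is a graded $\mathcal O(Y_-)$-module with weights at least $m$, then the cohomology of $N\otimes A$ has weights at least $m+a$. The symmetric statement holds for $Y_+$.*
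2. *Suppose $Y$ is smooth, and that along $Y^\lambda$ the positive and negative tangent weights sum to $\eta$ and $-\eta$. Then $\Gamma_{Y_+}(Y,A)$ has weights at most $b-\eta$, and $\Gamma_{Y_-}(Y,A)$ has weights at least $a+\eta$.*

*These statements also hold for each connected component of $Y^\lambda$ separately.*

*Proof.* The ring $\mathcal O(Y_-)$ is non-negatively graded, with degree zero part $\mathcal O(Y^\lambda)$. By the graded Nakayama lemma, $A|_{Y_-}$ has a finite filtration by pullbacks of the weight spaces of $A|_{Y^\lambda}$. This gives (1).

For (2), let $\nu$ be the normal bundle of $Y_+$. Its weights are negative and sum to $-\eta$. Local cohomology along $Y_+$ has an exhaustive filtration by shifts of $\Gamma(Y_+,A\otimes\det\nu\otimes\mathrm{Sym}^k\nu)$, and we apply (1). The case of $Y_-$ is the same. ∎

These definitions glue over $M_z$ to give closed subschemes $(Y_z)_\pm$ of $Y_z$. By the Rees construction, a map $[\mathbb A^1/\mathbb G_m]\to\mathcal J_z$ is a filtered sheaf whose associated graded lies in $\mathcal J_z$. So Lemma 2.5(2) tells us that
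$$F\in[(Y_z)_+/T]\iff z\text{ minimizes }\langle\lambda,-\rangle\text{ on }\Pi(F).\tag{1}$$
The same holds for $(Y_z)_-$ with maxima in place of minima.

For $q\in\mathfrak a_d$, we call an object $A\in\mathrm L_\theta(U)$ *$q$-strict* if it satisfies the following condition. Whenever $F\in U$ and $\lambda$ is a cocharacter of $\mathrm{Aut}(F)$ with $\langle\lambda,z-q\rangle>0$ for $z\in\Pi(F)$, the lowest permitted weight $\langle\lambda,\theta\rangle-\eta_\lambda/2$ does not occur in $A|_F$.

**Proposition 2.11.** *Let $\Omega\subset\mathfrak a_d$ be an open ball, let $q$ be any point of $\Omega$, and let $A\in\mathrm L_\theta(\mathcal J_\Omega)$ be $q$-strict. For every $A'\in\mathrm{Ind}(\mathrm L_\theta(\mathcal J_\Omega))$, restriction gives an isomorphism*
$$\mathrm{Hom}_{\mathcal J_\Omega}(A,A')\xrightarrow{\ \sim\ }\mathrm{Hom}_{\mathcal J_q}(A,A').$$

*Proof.* Both sides commute with colimits in $A'$, so we can assume that $A'$ is perfect. Consider the closed balls $\Omega_t=q+t(\overline\Omega-q)$ for $0\le t<1$. The open substacks $\mathcal J_{\Omega_t}$ increase from $\mathcal J_q$ to $\mathcal J_\Omega$, and they jump at finitely many values of $t$.

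At a jump, the new sheaves are those for which $\Pi(F)$ meets $\Omega_t$ but not its interior. By strict convexity the intersection is then a single point $z$. The new locus is thus a finite disjoint union of pieces $Z_z$. Each $Z_z$ is the intersection of the new locus with $\mathcal J_z$, so it is open and closed in that locus. By excision, it is enough to show that $\Gamma_{Z_z}(\mathcal J_z,A^\vee\otimes A')=0$.

Let $\lambda$ be the outward normal to $\Omega_t$ at $z$, so that $\langle\lambda,z-q\rangle>0$. Then $Z_z$ consists of the sheaves in $\mathcal J_z$ for which $z$ minimizes $\lambda$ on $\Pi(F)$. By Lemma 2.5(2), this condition only depends on the equalities and inequalities among the entries of $\lambda$. We can therefore replace $\lambda$ by an integral vector while keeping $\langle\lambda,z-q\rangle>0$. By (1), $Z_z=[(Y_z)_+/T]$.

Since $A$ is $q$-strict, the weights of $A^\vee\otimes A'$ along $Y_z^\lambda$ are strictly less than $\eta_\lambda$. By Lemmas 2.2 and 2.10, the local cohomology over any affine open subset of $M_z$ has negative weights. So it has no $T$-invariants. ∎

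**Proposition 2.12.** *An object of $\mathrm{Ind}(\mathrm L_\theta(\mathcal J_\Omega))$ that vanishes on the open substack of simple sheaves is zero.*

*Proof.* Suppose such an object $A$ is nonzero on $Y_q$ for some $q\in\Omega$. The non-simple locus in $Y_q$ is the union of the fixed loci of the non-constant vectors $\lambda\in\{0,1\}^n$. Remove the connected components of these fixed loci one at a time, stopping just before $A$ becomes zero. On the remaining open set, $A$ is nonzero and is supported on one component of some $Y_q^\lambda$.

By Sumihiro's theorem, this open set contains a $T$-stable affine open $Y$ on which $A\ne0$ and which meets no other component of $Y_q^\lambda$. Then
$$\Gamma_{Y_+}(Y,A)=\Gamma(Y,A)=\Gamma_{Y_-}(Y,A).$$
The bounds of Lemma 2.10(2) are preserved by colimits. So the weights of this complex are at most $\langle\lambda,\theta\rangle-\eta_\lambda/2$, and also at least $\langle\lambda,\theta\rangle+\eta_\lambda/2$. This is impossible, because $\eta_\lambda>0$. ∎

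### 2.5 Restriction to a Vacuum

Now let $S$ be any polarized family. We call $S$ a *chart* if it comes with a closed embedding in a marked family $B$, such that its polarization agrees on all subcurves with a vector in $\mathbb R^n$.

Every family has an étale cover by charts. Indeed, near a given fiber we can choose a section through each component. We then lift the resulting map to a smooth affine atlas of the stack of marked curves, and multiply the atlas by an affine space to obtain an embedding. The condition on the polarization holds after shrinking, since having degree zero on every component is an open condition on line bundles. Likewise, an affine scheme étale over a chart is again a chart.

Because $S$ is quasi-smooth, after shrinking further we can write $S=B\times_V\{0\}$ for a map from $B$ to a vector space $V$. Then $\mathcal J_S=\mathcal J_B\times_V\{0\}$ is a global complete intersection.

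**Definition 2.13.** The *local operators* of such a presentation are the elements of $H^0(S,\mathcal O_S)\otimes\mathrm{Sym}(V[-2])$. Their spectrum $S^{\rm cl}\times V^*$ is the *space of vacua*.

The local operators act naturally on $\mathcal O_S$-modules in any $B$-linear category. We'll use the following fact, which underlies the description of nilpotent singular support in [EY].

**Proposition 2.14** ([AG, Sections 5 and 9]). *For open $U\subset\mathcal J_S$, the scheme of singularities $\mathrm{Sing}(U)$ embeds linearly in $U\times V^*$. Let $\mathcal V\subset S^{\rm cl}\times V^*$ be closed and conical. An ind-coherent sheaf $A$ has singular support in the preimage of $\mathcal V$ if and only if $A[a^{-1}]=0$ for every homogeneous local operator $a$ vanishing on $\mathcal V$.*

We call a singular support condition a *vacuum condition* if it has this form étale locally on $S$. The zero section of $\mathrm{Sing}(\mathcal J_S)$ is an example, given by the vacuum $0\in V^*$.

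## 3 The Fourier Transform

Until Section 3.5 we work with a marked family. We fix integers $d,e$ and a polarization $\theta\in\mathfrak a_e$.

### 3.1 The Poincaré Sheaf and Its Charges

On the open substack of $\mathcal J\times_B\mathcal J$ where both sheaves are line bundles, we have the Deligne pairing
$$\det\Gamma(F\otimes G)\otimes\det\Gamma(F)^{-1}\otimes\det\Gamma(G)^{-1}\otimes\det\Gamma(\mathcal O_C).$$
It is symmetric and bimultiplicative. Let $P$ be its underived pushforward to $\mathcal J\times_B\mathcal J$. This construction commutes with smooth base change, so $P$ is defined universally over $\mathfrak B$.

**Proposition 3.1** (Arinkin; Melo–Rapagnetta–Viviani). *The sheaf $P$ is coherent, maximal Cohen–Macaulay, and flat over each factor.*

We recall the proof in Appendix A. Let's record some consequences.

For $F\in\mathcal J_b$, the restriction $P_F$ of $P$ to $\{F\}\times\mathcal J_b$ is maximal Cohen–Macaulay of generic rank one. The fibers $\mathcal J_b$ are Gorenstein, so the formation of $P^\vee=\mathcal Hom(P,\mathcal O)$ commutes with restriction to a point in either factor.

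Identities satisfied by the Deligne pairing extend to $P$, since isomorphisms of maximal Cohen–Macaulay sheaves extend across codimension two. So $P$ is symmetric, and it is invertible where either argument is a line bundle. For a line bundle $L$ and a smooth point $x$ we have, in families,
$$P(F,L\otimes G)\cong P(F,L)\otimes P(F,G),\qquad P(F,\mathcal O(x))\cong F_x.\tag{2}$$

The functor we want to study is
$$\Phi\colon\mathrm{Perf}(\mathcal J_\theta)_{-d}\to\mathrm{Perf}(\mathcal J^d),\qquad\Phi(E)=\mathrm{pr}_{1*}(P\otimes\mathrm{pr}_2^*E).$$
It preserves coherence because $M_\theta$ is projective over $B$.

**Lemma 3.2.** *Let $F\in\mathcal J_b$, and let $\lambda$ be a cocharacter of $\mathrm{Aut}(F)$. The summand of $P_F$ of weight $a$ is maximal Cohen–Macaulay. Its support is the closure of the locus of line bundles $G$ with $\langle\lambda,G\rangle=a$.*

*In particular, for any polarization $z$, the weights of $P_F$ over $\mathcal J_z$ lie in $\langle\lambda,z\rangle+[-\eta_\lambda/2,\eta_\lambda/2]$. The functor $\Phi$ takes values in $\mathrm L_\theta(\mathcal J^d)$.*

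*Proof.* A summand of a maximal Cohen–Macaulay sheaf is maximal Cohen–Macaulay, so its support is a union of irreducible components. Line bundles are dense in each component, and by (2) the weight at a line bundle $G$ is $\langle\lambda,G\rangle$. The bound now follows from Lemma 2.5(3). Finally, flatness gives $\Phi(E)|_F=\Gamma(\mathcal J_{\theta,b},P_F\otimes E)$, which proves the last claim. ∎

### 3.2 The Lowest Charge

Here is the estimate that controls the unstable locus.

**Proposition 3.3.** *Let $q\in\mathfrak a_d$ and $E\in\mathrm L_{-q}(\mathcal J_\theta)$. Then $\Phi(E)$ is $q$-strict.*

*Proof.* Fix $F\in\mathcal J^d_b$, a point $z\in\Pi(F)$, and a cocharacter $\lambda$ of $\mathrm{Aut}(F)$ with $\langle\lambda,z-q\rangle>0$. Write $\eta=\eta_\lambda$, which only depends on $\lambda$ and $C_b$. Let $N$ be the summand of $P_F$ over $\mathcal J_{\theta,b}$ on which $\lambda\subset\mathrm{Aut}(F)$ acts with weight $\langle\lambda,\theta\rangle-\eta/2$. We need to show that $\Gamma(\mathcal J_{\theta,b},N\otimes E)=0$.

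Regard $N$ as a $T$-equivariant sheaf on $Y=Y_{\theta,b}$. For the rest of the proof, all weights refer to the action of $\lambda\subset T$ on this second factor.

We first find the support $\Sigma$ of $N$, which we give its reduced structure. By Lemma 2.5(3), a line bundle $G\in\mathcal J_{\theta,b}$ satisfies $\langle\lambda,G\rangle=\langle\lambda,\theta\rangle-\eta/2$ exactly when $\theta$ maximizes $\lambda$ on $\Pi(G)$. By (1) and Lemma 3.2, $\Sigma$ is therefore a union of components of $Y$ contained in $Y_-$. Since $Y$ is reduced and $N$ has no embedded points, $N$ is an $\mathcal O_\Sigma$-module.

The map $Y_-\to Y^\lambda$ is a bundle of affine spaces, being the fiber over $b$ of the corresponding map for the smooth scheme $Y_\theta$. So $\Sigma$ is the preimage of a union $\Sigma^\lambda$ of components of $Y^\lambda$. Let $\Sigma^\circ$ be the preimage of the smooth locus of $\Sigma^\lambda$. It is smooth and dense in $\Sigma$, so $N|_{\Sigma^\circ}$ is a line bundle. Let $m$ be its weight at a fixed point $G\in\Sigma^\circ$. We claim that
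$$m\ge\langle\lambda,z\rangle+\eta/2.\tag{3}$$

To prove this we compute the dual of $N$. Duality for the closed embedding $\Sigma\subset Y$ gives, near $G$,
$$\mathcal Hom_Y(N,\mathcal O_Y)\cong N^{-1}\otimes\omega_{\Sigma^\circ}\otimes\omega_Y^{-1}.$$
By Lemma 2.2, the weight of $\omega_Y$ at $G$ is zero. The weight of $\omega_{\Sigma^\circ}$ is the sum of the positive cotangent weights, which is $\eta$. So the underived fiber of this dual at $G$ has weight $\eta-m$.

On the other hand, that fiber is a summand of the underived fiber of $P^\vee$ at $(F,G)$. We can compute the latter by restricting first to $\mathcal J_b\times\{G\}$, where $P^\vee$ becomes the dual of $P_G$. Since $F\in\mathcal J_z$, Lemma 3.2 with the factors exchanged bounds its weights above by $-\langle\lambda,z\rangle+\eta/2$. Hence $\eta-m\le-\langle\lambda,z\rangle+\eta/2$, which is (3).

Functions on $Y_-$ have non-negative weights, and sections of $N$ inject into sections over $\Sigma^\circ$. So over any affine open subset of $M_{\theta,b}$, all weights of $N$ are at least $\langle\lambda,z\rangle+\eta/2$. The weights of $E$ along $Y^\lambda$ are at least $-\langle\lambda,q\rangle-\eta/2$. By Lemma 2.10(1), the weights of $N\otimes E$ are at least $\langle\lambda,z-q\rangle>0$. So there are no invariants. ∎

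### 3.3 Generic Stability Conditions

Let $q\in\mathfrak a_d$ be generic, and write $\Phi_q(E)=\Phi(E)|_{\mathcal J_q}$. For $A\in\mathrm{Perf}(\mathcal J_q)_e$ define
$$\Psi_q(A)=\big(\mathrm{pr}_{2*}(P\otimes\mathrm{pr}_1^*A^\vee)\big)^\vee\in\mathrm{Perf}(\mathcal J_\theta)_{-d}.$$
The projection formula shows that $\Psi_q$ is left adjoint to $\Phi_q$. By Lemma 3.2 with the factors exchanged, $\Psi_q$ takes values in $\mathrm L_{-q}(\mathcal J_\theta)$.

**Proposition 3.4.** *The functor $\Psi_q$ is fully faithful. If $\theta$ is also generic, it is an equivalence.*

The second statement is the relative form of the main theorem of [MRV].

*Proof.* Identify $\mathrm{Perf}(\mathcal J_q)_e$ with $\mathrm{Perf}(M_q)$. The variety $M_q$ is smooth, of dimension $\ell=\dim B+p$. By Grothendieck duality $\Psi_q$ is an integral functor, so $\Phi_q\Psi_q$ has a coherent kernel $K$ on $M_q\times M_q$. Up to a fixed shift, $\Psi_q$ sends the skyscraper at $F$ to the dual of $P_F$. By adjunction, the derived fiber of $K$ at $(F,F')$ is therefore
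$$\mathrm{Hom}_{\mathcal J_\theta}(P_F,P_{F'})[\ell].$$
The sheaf $P_F$ has local projective dimension $\dim B$ on $\mathcal J_\theta$. The fibers of $M_\theta\to B$ have dimension at most $p$, since line bundles are dense in them. So $K$ has Tor-amplitude in $[-\ell,0]$.

Next we bound the support of $K$, following [Ar, Section 7]. Suppose $(F,F')$ lies in the support. Then both sheaves lie on the same curve $C=C_b$, and some $W=\mathrm{Ext}^i_{\mathcal J_{\theta,b}}(P_F,P_{F'})$ is nonzero. This space is finite-dimensional.

Let $J$ be the group of line bundles of degree zero on every component of $C$. It acts on $\mathcal J_{\theta,b}$ and on $M_{q,b}$. By (2), translation gives an isomorphism of vector bundles on $J$,
$$W\otimes\mathcal O_J\cong W\otimes P(F,-)^{-1}\otimes P(F',-).$$
Taking determinants, the line bundle $P(F,-)^{-1}\otimes P(F',-)$ is torsion. Pull it back along $x\mapsto\mathcal O(x-x_i)$ on each component of the smooth locus $C^{\rm sm}$. We find that $F$ and $F'$ have the same class in $\mathrm{Pic}(C^{\rm sm})\otimes\mathbb Q$.

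Let $\tilde p$ be the dimension of $\mathrm{Pic}^0(\widetilde C)$. The map $J\to\mathrm{Pic}^0(\widetilde C)$ is surjective, and $\mathrm{Pic}^0(\widetilde C)\to\mathrm{Pic}(C^{\rm sm})\otimes\mathbb Q$ has countable kernel. So for fixed $F$, the closed set of possible $F'$ pulls back, along every orbit map $J\to M_{q,b}$, to a subset of codimension at least $\tilde p$. It follows that this closed set has dimension at most $p-\tilde p$.

If $C$ has $c$ components, then $p-\tilde p=\delta(C)-c+1$. By Proposition 2.1(2), the part of the support lying over curves with invariants $\delta$ and $c$ has dimension at most
$$(\dim B-\delta)+p+(\delta-c+1)=\ell-c+1.$$
This is less than $\ell$ for reducible curves. For an integral curve, $P$ defines an equivalence between the derived categories of the compactified Jacobians [Ar, Theorem C]. So over integral curves the support lies in the diagonal.

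Thus $K$ has Tor-amplitude in $[-\ell,0]$ and support of codimension at least $\ell$. By the acyclicity lemma, used as in [BM], it is a Cohen–Macaulay sheaf of pure dimension $\ell$. Hence it is supported on the diagonal. Over smooth curves it is the structure sheaf of the diagonal, by Mukai's theorem [Mu]. Having no embedded points, $K$ is a rank one maximal Cohen–Macaulay module on the smooth diagonal, and so a line bundle.

We have shown that the monad $\Phi_q\Psi_q$ is given by tensoring with a line bundle. Its unit becomes split injective after applying the monad, so it is already split injective. Comparing the dimensions of fibers, the unit is an isomorphism. So $\Psi_q$ is fully faithful.

If $\theta$ is generic, the same argument with the factors exchanged shows that $\Phi_q$ is fully faithful. The two functors are then inverse equivalences. ∎

### 3.4 The Equivalence for Marked Families

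For an open ball $\Omega\subset\mathfrak a_d$, let $\mathcal D_\Omega\subset\mathrm{Perf}(\mathcal J_\theta)_{-d}$ be the thick subcategory generated by the images of $\Psi_q$ for generic $q\in\Omega$.

**Theorem 3.5.**

1. *The functor $\Phi$ induces an equivalence $\mathcal D_\Omega\simeq\mathrm L_\theta(\mathcal J_\Omega)$.*
2. *Let $\Omega\subset\Omega'$ be open balls, $E\in\mathcal D_\Omega$ and $A'\in\mathrm L_\theta(\mathcal J_{\Omega'})$. Then restriction gives an isomorphism $\mathrm{Hom}_{\mathcal J_{\Omega'}}(\Phi E,A')\cong\mathrm{Hom}_{\mathcal J_\Omega}(\Phi E,A')$.*
3. *Every object of $\mathrm{Perf}(\mathcal J_\theta)_{-d}$ lies in some $\mathcal D_\Omega$.*

*Proof.* Let $q\in\Omega$ be generic and $A\in\mathrm{Perf}(\mathcal J_q)_e$. By Proposition 3.3, the object $\Phi\Psi_qA$ is $q$-strict. Propositions 2.11 and 3.4 then give
$$\mathrm{Hom}_{\mathcal J_\Omega}(\Phi\Psi_qA,A')\cong\mathrm{Hom}_{\mathcal J_q}(\Phi_q\Psi_qA,A')\cong\mathrm{Hom}_{\mathcal J_q}(A,A')\tag{4}$$
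for every $A'\in\mathrm{Ind}(\mathrm L_\theta(\mathcal J_\Omega))$. The right-hand side doesn't depend on $\Omega$, which proves part 2.

Now take $A'=\Phi E'$. The composite of $\mathrm{Hom}(\Psi_qA,E')\to\mathrm{Hom}_{\mathcal J_\Omega}(\Phi\Psi_qA,\Phi E')$ with (4) is the adjunction isomorphism. So $\Phi$ is fully faithful on $\mathcal D_\Omega$.

Suppose $A'$ is right orthogonal to the image. By (4), it vanishes on $\mathcal J_q$ for every generic $q\in\Omega$. By Lemma 2.5(1), these substacks contain all the simple sheaves in $\mathcal J_\Omega$. So $A'=0$ by Proposition 2.12. The image of $\mathcal D_\Omega$ is thus an idempotent complete full subcategory of compact generators. It must be all of $\mathrm L_\theta(\mathcal J_\Omega)$, which proves part 1.

For part 3, recall that $Y_\theta$ is affine over $M_\theta$, which is projective over the affine scheme $B$. So $\mathrm{Perf}(\mathcal J_\theta)_{-d}$ is generated as a thick subcategory by the line bundles $E=\mathcal O(\chi)\otimes\mathcal O_{M_\theta}(k)$. Here $\chi$ is a character of $T$ with $\sum\chi_i=-d$.

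Given such an $E$, choose a generic $q\in\mathfrak a_d$ with $\sum|\chi_i+q_i|\le1$. For any cocharacter $\lambda$ of a stabilizer,
$$|\langle\lambda,\chi+q\rangle|\le\tfrac12(\max\lambda-\min\lambda)\le\eta_\lambda/2.$$
Hence $E\in\mathrm L_{-q}(\mathcal J_\theta)$.

Choose a ball around $\theta$ small enough that its open substack is $\mathcal J_\theta$, and a generic point $\theta'$ in this ball. Because $q$ is generic, the endpoints of the intervals defining $\mathrm L_{-q}$ are not integers when $\lambda$ is non-constant. So every object of $\mathrm L_{-q}(\mathcal J_\theta)$ is $\theta'$-strict. By Proposition 2.11, restriction from $\mathrm L_{-q}(\mathcal J_\theta)$ to $\mathcal J_{\theta'}$ is fully faithful.

By Proposition 3.4, there is an $A$ such that $E$ and $\Psi_qA$ have isomorphic restrictions to $\mathcal J_{\theta'}$. Both objects lie in $\mathrm L_{-q}(\mathcal J_\theta)$, so $E\cong\Psi_qA$. ∎

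### 3.5 Arbitrary Families and Vacua

We now let $S$ be any family, with a polarization $\theta$ of degree $e$. Pull back $P$ from $\mathfrak B$ and use it as a kernel. On a chart, the projection formula gives $i_*\Phi=\Phi i_*$. So by Lemmas 2.8 and 3.2 we obtain a functor
$$\Phi\colon\mathrm{Coh}(\mathcal J_{S,\theta})_{-d}\to\mathrm L_\theta(\mathcal J^d_S).$$
We extend it by colimits.

**Theorem 3.6.** *The functor*
$$\Phi\colon\mathrm{IndCoh}(\mathcal J_{S,\theta})_{-d}\to\mathrm{IndL}_\theta(\mathcal J^d_S)$$
*is an $S$-linear equivalence. An object $E$ satisfies a vacuum condition if and only if $\Phi(E)$ does.*

*Proof.* Suppose first that $S\subset B$ is a chart. For open $U\subset\mathcal J_B$, coherent complexes on $U\times_BS$ are the same as $\mathcal O_S$-modules in $\mathrm{Perf}(U)$. By Lemma 2.8, $\mathrm L_\theta(\mathcal J_{S,\Omega})$ is the category of $\mathcal O_S$-modules in $\mathrm L_\theta(\mathcal J_{B,\Omega})$. Let $\mathcal D_{S,\Omega}$ be the category of $\mathcal O_S$-modules in $\mathcal D_\Omega$.

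All three parts of Theorem 3.5 carry over to these categories. Part 1 does so because the equivalence is $B$-linear, and part 3 is immediate. For part 2, compute morphisms of modules using the bar resolution.

By part 2, for $E\in\mathcal D_{S,\Omega}$ and $A\in\mathrm{IndL}_\theta(\mathcal J_S^d)$ we have
$$\mathrm{Hom}(\Phi E,A)=\mathrm{Hom}_{\mathrm{IndCoh}(\mathcal J_{S,\Omega})}(\Phi E,A).$$
So $\Phi E$ is compact. By parts 1 and 3, $\Phi$ is fully faithful on coherent complexes, and its image generates the limit category. It is therefore an equivalence.

For general $S$, choose a finite étale cover by charts, meaning finitely many étale maps that are jointly surjective. Their iterated fiber products over $S$ are again charts. Ind-coherent sheaves satisfy étale descent and $\Phi$ commutes with étale pullback, so $\Phi$ is fully faithful. An object of the limit category has a preimage on each chart. Full faithfulness supplies descent data for these preimages, so they glue.

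Finally, on a chart $\Phi$ is induced by a $B$-linear functor, so it commutes with the local operators. Hence $\Phi(E)[a^{-1}]\cong\Phi(E[a^{-1}])$ for every homogeneous local operator $a$. Since $\Phi$ is conservative, the last claim follows from Proposition 2.14. ∎

## 4 Consequences

### 4.1 Higgs Bundles

Let's return to the curve $X$. Write $\mathbb B\subset\bigoplus_{k=1}^rH^0(X,K_X^k)$ for the open subset where the spectral curve $\pi\colon C\to X$ is reduced. These curves are connected and locally planar, with $\omega_C\cong\pi^*K_X^r$ and $p=r^2(g-1)+1$.

**Theorem 4.1.** *For all $r,d,e$, the Poincaré sheaf defines $\mathbb B$-linear equivalences*
$$\mathrm{IndCoh}(\mathcal H(e)^{\rm ss})_{-d}\simeq\mathrm{IndL}(\mathcal H(d))_e,\qquad\mathrm{IndCoh}_{\mathcal N}(\mathcal H(e)^{\rm ss})_{-d}\simeq\mathrm{IndL}_{\mathcal N}(\mathcal H(d))_e .$$

*Proof.* We first identify the stacks. Fix a square root of $K_X$. The spectral correspondence [BNR, Sc], in the form $F\mapsto\pi_*F\otimes K_X^{(r-1)/2}$, identifies $\mathcal J^d_{\mathbb B}$ with the classical truncation of $\mathcal H(d)$.

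Splitting off the trace of the Higgs field gives
$$\mathrm{Higgs}(d)=\mathrm{Higgs}^0(d)\times H^0(X,K_X)\times\mathrm{Spec}\,\mathbb C[\epsilon].$$
Here $\mathrm{Higgs}^0$ parametrizes traceless Higgs fields, and $\epsilon$ has degree $-1$ and accounts for $H^1(X,K_X)$. The product of the first two factors is quasi-smooth of virtual dimension $2p-1$. Over $\mathbb B$ its classical truncation has dimension $\dim\mathbb B+p-1=2p-1$, so it is classical there. Therefore
$$\mathcal H(d)\cong\mathcal J^d_S,\qquad S=\mathbb B\times\mathrm{Spec}\,\mathbb C[\epsilon].$$

Choose $x\in X$ and take $\theta=\frac er\,\pi^*\mathcal O(x)$. Both $\theta_D$ and $\deg(\omega_C|_D)$ are proportional to the degree of $D$ over $X$. So $\theta$-semistability is slope semistability of Higgs bundles. Moreover, $\langle\lambda,\theta\rangle$ is $e/r$ times the weight of the determinant of the universal bundle at $x$. This is the center of the interval that defines $\mathrm{IndL}(\mathcal H(d))_e$ in [PT1]. The first equivalence is now Theorem 3.6.

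By Serre duality, the fiber of $\mathrm{Sing}(\mathcal H(d))$ at $F$ is $\mathrm{End}(F)$, and $\mathcal N$ consists of the nilpotent endomorphisms. This algebra is a product of fields, so $\mathcal N$ is the zero section. Nilpotent singular support is thus the restriction to the vacuum $0$, and coherent complexes satisfying it are the perfect ones. By Theorem 3.6, $\Phi$ identifies $\mathrm{IndCoh}_{\mathcal N}$ with $\mathrm{IndL}\cap\mathrm{IndCoh}_{\mathcal N}$.

The category $\mathrm{IndL}_{\mathcal N}$ is defined by imposing the singular support condition before ind-completing. It is therefore contained in this intersection. Conversely, $\mathrm{IndCoh}_{\mathcal N}(\mathcal H(e)^{\rm ss})=\mathrm{QCoh}(\mathcal H(e)^{\rm ss})$ is generated by perfect complexes, since the semistable stack is a quotient of a quasi-projective derived scheme by a reductive group. Their images are coherent objects of the limit category with nilpotent singular support. So the intersection equals $\mathrm{IndL}_{\mathcal N}$. ∎

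**Remark 4.2.** The equivalence has the expected Whittaker normalization. Take $d=0$, and let $s\colon S\to\mathcal J_S^0$ be the Hitchin section, given by $\mathcal O_C$. The kernel is trivial along $s$. So for quasi-coherent $E$,
$$\mathrm{Hom}(\Phi(\mathcal O),\Phi(E))\cong\Gamma(\mathcal H(e)^{\rm ss},E)\cong\Gamma(S,s^*\Phi(E)).$$
That is, $\Phi(\mathcal O)$ corepresents restriction to the Hitchin section on $\mathrm{IndL}_{\mathcal N}$.

### 4.2 Quasi-BPS Categories

Imposing both semistability and the weight condition gives the *quasi-BPS categories* $\mathrm L_\theta(\mathcal J_{S,q})$. For Higgs bundles, Pădurariu and Toda [PT2] conjectured that they are symmetric under exchanging the degree and the weight. We obtain this symmetry for all families of reduced curves.

**Corollary 4.3.** *For any family $S$ and any polarizations $q$ and $\theta$, the Poincaré sheaf defines an equivalence*
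$$\mathrm L_{-q}(\mathcal J_{S,\theta})\simeq\mathrm L_\theta(\mathcal J_{S,q}).$$

*Proof.* By passing to modules and applying étale descent, as in Theorem 3.6, we reduce to the case of a marked family.

Let $E,E'\in\mathrm L_{-q}(\mathcal J_\theta)$, and choose a ball $\Omega'$ containing $q$ with $E,E'\in\mathcal D_{\Omega'}$. Theorem 3.5 and Propositions 3.3 and 2.11 give
$$\mathrm{Hom}(E,E')\cong\mathrm{Hom}_{\mathcal J_{\Omega'}}(\Phi E,\Phi E')\cong\mathrm{Hom}_{\mathcal J_q}(\Phi E,\Phi E').$$
So the functor is fully faithful.

Now choose a ball $\Omega$ around $q$ with $\mathcal J_\Omega=\mathcal J_q$. For generic $q'\in\Omega$ we have $\mathcal J_{q'}\subset\mathcal J_q$. By Lemma 3.2, the image of $\Psi_{q'}$ then lies in $\mathrm L_{-q}(\mathcal J_\theta)$. So this category contains $\mathcal D_\Omega$, and essential surjectivity follows from Theorem 3.5(1). ∎

**Remark 4.4.** The conjecture over non-reduced spectral curves remains open. Our argument uses reducedness in two essential places: the construction of the kernel on the whole stack, and the density of line bundles in Lemma 3.2. Non-reduced curves are also exactly where nonzero nilpotent endomorphisms appear, so that the vacuum $0$ sees more than quasi-coherent sheaves. We make no claims about groups other than $\mathrm{GL}_r$.

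## Appendix A The Poincaré Sheaf for Versal Families

Proposition 3.1 is proved in [Ar] for integral curves, and in [MRV] for simple sheaves on a reduced curve. We recall the argument, following Arinkin closely, to make clear that it applies to all sheaves in a versal family $\mathcal C\to B$. The statements are étale local on $B$. So we can assume that there is a relatively ample divisor contained in the smooth locus.

### A.1 The Abel Map

Let $H_m=\mathrm{Hilb}^m(\mathcal C/B)$. Its fibers are reduced local complete intersections of pure dimension $m$, in which subschemes of the smooth locus are dense [AIK, BGS]. Since the family is versal, $H_m$ is smooth [Sh]. It is therefore flat over $B$.

Given $F\in\mathcal J$, choose a multiple $L$ of the ample divisor such that $F\otimes L$ is globally generated and has no $H^1$. Consider pairs consisting of a sheaf $F'$ near $F$ and a section of $F'\otimes L$ that is nonzero at each generic point of the curve. These pairs form an open subset of a vector bundle over a neighborhood of $F$, with nonempty fiber at $F$.

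Torsion-free sheaves on Gorenstein curves are reflexive, and their duals commute with base change. So dualizing the section identifies the space of pairs with an open subscheme of some $H_m$. Thus $\mathcal J$ has a smooth cover by open subschemes of the $H_m$, through the maps $Z\mapsto I_Z^\vee\otimes L^{-1}$. These maps have relative dimension $m+1-p$. Proposition 2.1(1) follows.

### A.2 Proof of Proposition 3.1

After shrinking $B$, embed $\mathcal C$ in a smooth family of surfaces $\mathcal S\to B$, using [AK]. Let $\widetilde H$ be the isospectral Hilbert scheme, with its projections
$$\mathrm{Hilb}^m(\mathcal S/B)\xleftarrow{\ \psi\ }\widetilde H\xrightarrow{\ \sigma\ }\mathcal S^m .$$
Haiman's theorem [Ha] says that $\psi$ is finite and flat. Write $\mathcal G$ for the universal sheaf on $\mathcal S\times_B\mathcal J$, and $\mathcal O^{[m]}$ for the tautological bundle. On $\mathrm{Hilb}^m(\mathcal S/B)\times_B\mathcal J$ define
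$$Q=(\psi_*\sigma^*\mathcal G^{\boxtimes m})^{\rm sign}\otimes\det(\mathcal O^{[m]})^{-1}.$$

For each $G\in\mathcal J_b$, the sheaf $G^{\boxtimes m}$ has a locally free resolution of length $m$ on $\mathcal S_b^m$. The punctual Hilbert scheme of length $k$ on a surface has dimension $k-1$. So $\sigma^{-1}(C_b^m)$ has codimension $m$ in the Cohen–Macaulay scheme $\widetilde H_b$. By the acyclicity lemma, $\sigma^*G^{\boxtimes m}$ is a Cohen–Macaulay sheaf of codimension $m$. Hence $Q$ is a sheaf, flat over $\mathcal J$, whose fibers are Cohen–Macaulay of codimension $m$.

Consider the open set where the subscheme $Z$ avoids the singular points of the curve. There the curve is smooth and $G$ is invertible near $Z$. Arinkin's computation [Ar, Sections 4 and 5] is local near $Z$. It shows that, on this open set, $Q$ is the pushforward from $H_m\times_B\mathcal J$ of the line bundle
$$\det\Gamma(G|_Z)\otimes\det\Gamma(\mathcal O_Z)^{-1}.$$
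This is the Deligne pairing of $\mathcal O(Z)$ with $G$.

By flatness, the associated points of $Q$ lie over smooth curves, and hence in this open set. So $Q$ is scheme-theoretically supported on $H_m\times_B\mathcal J$, where it is maximal Cohen–Macaulay. It is then the extension of the Deligne pairing across a subset of codimension at least two.

The pairing of $L$ with $G$ extends to a line bundle on $\mathcal J$, because $L$ is a divisor in the smooth locus. By flat base change, the pullback of $P$ along the Abel map is $Q$ tensored with the inverse of this line bundle. So $P$ is coherent, maximal Cohen–Macaulay, and flat over the second factor. Flatness over the first factor follows by symmetry. ∎
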